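\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Mm}{\mathfrak{M}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\Ubar}{\overline{U}}
\newcommand{\op}[1]{\operatorname{#1}}

\title{Harmonic bundles from integrable systems\\ on cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
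Donagi and Pantev proposed to build Hecke eigensheaves by pushing a line
bundle forward from a Hitchin fiber and finding a harmonic metric on the
result. We prove that this metric exists for every reductive group and
every genus at least two, and for parahoric Hitchin systems. In fact it
exists for every homogeneous algebraically completely integrable system on
a cotangent bundle whose Hamiltonians are finite on the cotangent fibers.
The resulting local systems are dense in an irreducible component of a
relative character variety, and the Hitchin system of that component is
birational to the dual of the given system. The parabolic structure is
obtained by quantizing the fiber and taking the classical limit of
Deligne's extension.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Spectral varieties and geometric Langlands}

Let $C$ be a complex projective curve of genus at least $2$ and let $G$ be
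a reductive group. A Hecke eigensheaf on the moduli of $G$-bundles
restricts to a local system on the open set $U$ of very stable bundles,
those with no nonzero nilpotent Higgs field. Donagi and Pantev \cite{DP09}
proposed to recover this local system from abelian data. A general Hitchin
fiber $P$ is an abelian variety, and $P\cap T^*U$ is a finite cover of $U$.
The direct image of a degree zero line bundle on $P$ is therefore a Higgs
bundle on $U$. A harmonic metric would turn it into a local system, which
is expected to be the eigensheaf.

By Mochizuki's theorem \cite{Moc}, finding the metric is an algebraic
problem. One has to extend the Higgs bundle to a normal crossings
compactification of $U$ as a parabolic bundle with vanishing Chern classes.
We call this the \emph{construction problem}. It was solved in rank $2$ on
$\mathbb{P}^1$ with five marked points by Donagi and Pantev \cite{DP22}, and
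in rank $2$ and genus $2$ by Donagi, Pantev and Simpson \cite{DPS}. Both
solutions rest on an explicit resolution of the wobbly divisor, which is
the boundary of $U$, and on long Chern class computations. The paper
\cite{DPS} also treats rank $2$ in higher genus, starting from Drinfeld's
eigensheaves, and it asks for a construction that is uniform in $G$.

There are other ways of passing from a Hitchin fiber to a flat object.
Beilinson and Drinfeld \cite{BD} quantize the Hitchin Hamiltonians, which
handles the trivial line bundle. Arinkin \cite{Ari} and Arinkin, Block and
Pantev \cite{ABP} deform spectral data and Fourier--Mukai transforms
formally in a parameter $\hbar$. Shende \cite{She} uses Floer theory to
attach to a smooth Hitchin fiber a microsheaf over the Novikov field. The
proof of the geometric Langlands conjecture \cite{GR} supplies all the
eigensheaves. These works do not identify a harmonic bundle with the
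prescribed spectral data.

Here we solve the construction problem in general. The solution makes no
use of the group or of the curve, and it requires no knowledge of the
singularities of the wobbly divisor. The only input is complete
integrability.

\subsection{Conical integrable systems}

Let $U$ be a smooth connected quasi-projective complex variety of dimension
$n$. Write $\pi:T^*U\to U$ for the projection, $\alpha$ for the tautological
$1$-form, and $\omega=d\alpha$. The group $\Gm$ scales the fibers, and
$\omega$ has weight $1$.

\begin{definition}\label{def:system}
A \emph{conical integrable system} on $U$ is an equivariant morphism
$h:T^*U\to B=\op{Spec}A$, where $A=\bigoplus_{d\ge0}A_d$ is a finitely
generated normal graded domain with $A_0=\cc$, such that:
\begin{enumerate}
\item[(a)] the map $(\pi,h):T^*U\to U\times B$ is finite and surjective;
\item[(b)] for some smooth dense invariant open set $B^\circ\subset B$, the
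variety $h^{-1}(B^\circ)$ embeds equivariantly as a dense open subset of a
smooth projective family $M^\circ\to B^\circ$ of abelian varieties (without
chosen origin), and $\omega$ extends to a symplectic form on $M^\circ$ for
which the fibers are Lagrangian.
\end{enumerate}
\end{definition}

Condition (a) says that every point of $U$ is very stable. Condition (b) is
algebraic complete integrability. Hitchin systems are examples, with $U$ a
connected component of the moduli of bundles that are regularly stable and
very stable \cite{Hit,Fal}. So are parahoric Hitchin systems \cite{BKV} and
the systems on general intersections of two quadrics of any dimension
\cite{BEHLV}. If the general fiber is disconnected, one first passes to the
Stein factorization.

Let $r$ be the degree of $(\pi,h)$ and let $P_b$ be the fiber of $M^\circ$
over $b$. The \emph{dual system} is $M^\vee=\op{Pic}^0(M^\circ/B^\circ)$.
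A point $(b,L)$ of $M^\vee$ determines a Higgs bundle of rank $r$ on $U$,
\[
E_{b,L}=\pi_*\bigl(L|_{P_b\cap T^*U}\bigr),\qquad
\theta=\text{multiplication by }\alpha .
\]

\subsection{Main theorems}

Fix a conical integrable system. All statements below hold after shrinking
$B^\circ$. By a \emph{compactification} of $U$ we mean a smooth projective
variety $\Ubar\supset U$ whose boundary $W$ is a simple normal crossings
divisor.

\begin{theorem}\label{mt:harmonic}
There is a compactification $(\Ubar,W)$ such that, for every
$(b,L)\in M^\vee$, the Higgs bundle $E_{b,L}$ extends to a stable
logarithmic parabolic Higgs bundle on $(\Ubar,W)$ with rational weights,
nilpotent residues and vanishing parabolic Chern numbers. Hence $E_{b,L}$
carries a tame pluriharmonic metric. The associated local system is
irreducible, with quasi-unipotent monodromy around $W$.
\end{theorem}

The parabolic structure comes from the following recipe.

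\begin{theorem}\label{mt:quantum}
The Higgs bundle $E_{b,L}$ is the reduction modulo $\hbar$ of an algebraic
vector bundle with flat $\hbar$-connection on
$U\times\op{Spec}\cc[[\hbar]]$, whose generic fiber has regular
singularities and rational exponents. The parabolic bundle of
Theorem~\ref{mt:harmonic} is the reflexive hull of the limit at $\hbar=0$
of the Deligne extension of this connection.
\end{theorem}

Let $\mathbf{c}$ be a collection of quasi-unipotent conjugacy classes in
$GL_r(\cc)$, one for each component of $W$. Write $\bM(U,\mathbf{c})$ for
the variety of irreducible local systems on $U$ with these local
monodromies.

\begin{theorem}\label{mt:component}
For a suitable $\mathbf{c}$, the variety $\bM(U,\mathbf{c})$ has an
irreducible component $Z$ of dimension $2n$ with the following property.
Viewed as a moduli space of parabolic Higgs bundles, $Z$ is birational to
$M^\vee$, and the point corresponding to a general $(b,L)$ restricts on $U$
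to $E_{b,L}$.
\end{theorem}

Thus a dense open subset of the dual system is homeomorphic to a dense open
subset of a component of a character variety of $\pi_1(U)$. This gives a
converse to Hitchin's theorem that moduli of Higgs bundles are integrable
systems.

\begin{corollary}\label{cor:converse}
Let $M$ be a smooth connected symplectic variety with a $\Gm$-action for
which the symplectic form has weight $1$. Let $M\to B$ be an equivariant
projective Lagrangian fibration with connected fibers onto a normal affine
cone. Then the dual fibration is birational to the Hitchin fibration of an
irreducible component of a relative character variety of a smooth
quasi-projective variety.
\end{corollary}

Our results concern the construction problem. We do not prove the Hecke
property when $h$ is a Hitchin system. We also make no claim that the
parabolic structure is unique. Already in genus $2$ the same spectral cover
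supports two different ones \cite[Sections 5 and 11]{DPS}.

\subsection{Structure of the paper}

In Section~\ref{sec:general} we enlarge $U$ to an orbifold $\Xx$ whose
cotangent bundle contains a general fiber up to codimension $2$. We then
complete $T^*\Xx$ to a symplectic variety that is projective over $B$. The
use of the minimal model program for this purpose follows Sacc\`a
\cite{Sac} and Liu, Liu and Xu \cite{LLX}.

In Section~\ref{sec:quant} we quantize the completion and the line bundle
$L$, using \cite{BK} and \cite{BGKP}. This produces a formal connection
whose poles could grow with the power of $\hbar$. We make it algebraic by an
argument modeled on Grothendieck's existence theorem.

In Section~\ref{sec:regular} we prove that the connection is regular. Its
$p$-curvature turns out to be supported on a fiber of $h$, and Katz's method
\cite{Kat} then applies. For the quantum Hitchin system, the relation
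between $p$-curvature and Hitchin fibers appears in \cite{BT}.

In Section~\ref{sec:parabolic} we set $\hbar=0$ and prove
Theorems~\ref{mt:harmonic} and~\ref{mt:quantum}. Section~\ref{sec:component}
contains the proofs of Theorem~\ref{mt:component} and
Corollary~\ref{cor:converse}.

\section{General considerations}\label{sec:general}

Fix homogeneous generators $H_1,\dots,H_N$ of $A$ of positive degree. We
will shrink $B^\circ$ finitely many times without comment. The form $\alpha$
is the contraction of $\omega$ with the Euler vector field, so it is regular
on $M^\circ$.

\subsection{Poles at infinity}

Let $W_0$ be a boundary component of a compactification and let $\Oo$ be its
local ring. Choose \'etale coordinates $(t,x_2,\dots,x_n)$ with
$W_0=\{t=0\}$, and write
\[
\alpha=\tau\,\frac{dt}{t}+\sum_{i\ge2}\xi_i\,dx_i .
\]

\begin{lemma}\label{lem:poles}
The characteristic polynomials of $\tau,\xi_2,\dots,\xi_n$ over
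$\cc(U\times B)$ have coefficients in $\Oo\otimes A$. The one for $\tau$ is
congruent to $y^r$ modulo $t$.
\end{lemma}

\begin{proof}
By finiteness and normality the coefficients lie in $\cc(U)\otimes A$. So it
suffices to check the assertion at each $b\in B^\circ$. Consider an
extension of $\op{ord}_{W_0}$ to $\cc(P_b)$, with ramification index $e$. It
is the order along a divisor on a smooth model of $P_b$, and
$(t^{1/e},x_2,\dots,x_n)$ are \'etale local coordinates at a general point
of that divisor. The form $\alpha|_{P_b}$ is regular on every smooth model.
Hence $\tau$ has positive valuation and the $\xi_i$ have nonnegative
valuation.
\end{proof}

Let $w$ be a divisorial valuation of $\cc(T^*U)$ that is nonnegative on $A$
and has no center on $T^*U$. By condition (a), its restriction to $\cc(U)$
has no center on $U$. A nontrivial restriction of a divisorial valuation is
divisorial. Therefore
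\begin{equation}\label{eq:restrict}
w|_{\cc(U)}=e\cdot\op{ord}_{W_0}
\end{equation}
for an integer $e\ge1$ and a boundary component $W_0$ of some
compactification. Lemma~\ref{lem:poles} gives $w(\tau)>0$ and
$w(\xi_i)\ge0$. This proves the following.

\begin{corollary}\label{cor:extends}
The forms $\alpha$ and $\omega$ are regular along every divisorial valuation
of $\cc(T^*U)$ that is nonnegative on $A$.
\end{corollary}

\subsection{An orbifold extension}

\begin{proposition}\label{prop:orbifold}
There are a compactification $(\Ubar,W)$, components $W_j$ of $W$ indexed by
a set $J$, and integers $e_j\ge1$, with the following property. Let
$\overline{\Xx}$ be the root stack of $\Ubar$ with index $e_j$ along $W_j$.
Let $\Xx\subset\overline{\Xx}$ be the union of $U$ and of small dense open
subsets of the $W_j$. Then $h$ extends to $T^*\Xx$. Over $B^\circ$, the
stack $T^*\Xx$ is an open subset of $M^\circ$ whose complement has
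codimension at least $2$ in every fiber.
\end{proposition}

\begin{proof}
Let $D$ be a prime divisor of $M^\circ$ that does not meet $T^*U$. It
dominates $B$, because $T^*U$ meets every fiber. Apply \eqref{eq:restrict}
to $w=\op{ord}_D$, and let $\Xx_e$ be the root stack of index $e$ along
$W_0$. Then $u=t^{1/e}$ is \'etale locally an equation of $D$, and $D$
dominates $W_0$. So $M^\circ\dashrightarrow\Xx_e$ is a smooth morphism at
the generic point of $D$.

There the pullback of $\Omega^1_{\Xx_e}$ is a subbundle of
$\Omega^1_{M^\circ}$. It contains $\alpha$ generically, hence everywhere.
Thus $\alpha$ defines a map to $T^*\Xx_e$ extending the identity of $T^*U$.
This map preserves the symplectic forms, so it is \'etale. It therefore
identifies $D$ birationally with the divisor $u=0$ of $T^*\Xx_e$. In
particular $D$ is determined by $(W_0,e)$, and the $H_i$ are regular along
$u=0$.

We claim that $W_0$ determines $e$. Suppose another such divisor $D'$ gives
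$(W_0,e')$ with $e'<e$. Put $u'=t^{1/e'}$, and let $\xi_u$ and $\xi_{u'}$
be the momenta conjugate to $u$ and $u'$. Then
\[
\xi_u=(e/e')\,t^{1/e'-1/e}\,\xi_{u'}
\]
vanishes along $D'$. So $H_i|_{D'}$ does not depend on $\xi_{u'}$, which
means that $\{H_i,u'\}=0$ on $D'$. The Hamiltonian vector fields of the
$H_i$ are then tangent to $D'$. They span the tangent spaces of the fibers
of $M^\circ$, so $D'$ is a union of fibers. This is a contradiction.

Choose a compactification on which all the divisors $W_0$ obtained in this
way appear, and call them $W_j$. The $H_i$ are then regular on $T^*\Xx$.
Over $B^\circ$ the birational map $T^*\Xx\dashrightarrow M^\circ$ is a
morphism, since the source is smooth and the fibers of $M^\circ$ contain no
rational curves. It is symplectic, hence \'etale, and so it is an open
embedding. Its image meets every divisor of $M^\circ$. Shrinking $B^\circ$
gives the last assertion.
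\end{proof}

We take $\Xx$ small enough that the $W_j$ are disjoint in $\Xx$, each being
covered by one system of coordinates as above. Put
$P_b^\circ=P_b\cap T^*\Xx$. Then
\begin{equation}\label{eq:functions}
\Gamma(P_b^\circ,\Oo)=\cc,\qquad \Gamma(T^*\Xx,\Oo)=A .
\end{equation}
The first equality is Hartogs' theorem. It shows that a function on $T^*\Xx$
lies in $\cc(B)$, and then it lies in $A$ by condition (a) and normality.

\subsection{A symplectic completion}

Let $Y$ be the coarse space of $T^*\Xx$. The map $T^*\Xx\to Y$ is an
isomorphism in codimension $1$, since the stabilizers are nontrivial only
where $u=\xi_u=0$. Recall that a normal variety is \emph{symplectic} if its
smooth locus has a symplectic form that extends to any resolution.

\begin{proposition}\label{prop:completion}
There is a symplectic variety $M\supset Y$ with a $\Gm$-action, projective
over $B$ and equal to $M^\circ$ over $B^\circ$.
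\end{proposition}

\begin{proof}
Start from the projective completion of $T^*\overline{\Xx}$. Resolve its
rational map to a projective closure of $B$ by equivariant blow-ups away
from $T^*\Xx$. Let $\overline{Y}$ be the coarse space of the preimage of
$B$. It is projective over $B$, contains $Y$, and has quotient
singularities. By Corollary~\ref{cor:extends}, the canonical divisor
$K=\op{div}(\omega^n)$ is effective. It is disjoint from $Y$.

Over $B^\circ$ there is a birational morphism $\overline{Y}\to M^\circ$, and
$M^\circ$ is a good minimal model. A klt variety that is projective over $B$
and has a good minimal model over a dense open subset has one over $B$, and
a minimal model program with scaling reaches one; see
\cite[Theorem 1.1]{HX} and \cite[Proposition 2.5]{Lai}. Let $M$ be the
result. Each step is equivariant because $\Gm$ is connected. Each step is an
isomorphism on $Y$, because a $K$-negative curve lies in the support of $K$.

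Since $B$ is affine, some multiple $mK_M$ is globally generated. By
\eqref{eq:functions} all its sections belong to $A\cdot(\omega^n)^m$. Hence
$\op{div}(\omega^n)=0$ on $M$. Together with Corollary~\ref{cor:extends},
this says that $M$ is symplectic.

Over $B^\circ$ the program runs over $M^\circ$, since the contracted rays
are spanned by rational curves. The resulting morphism $M\to M^\circ$ is
crepant with smooth target, so it is an isomorphism.
\end{proof}

A symplectic variety has rational singularities. Outside a closed subset of
codimension at least $4$ it is locally the product of a Du Val singularity
and a smooth variety \cite{Kal}. Let $\Mm$ be the canonical smooth
Deligne--Mumford stack over the open subset where $M$ has quotient
singularities. It is symplectic, and it contains $T^*\Xx$ and $M^\circ$ as
open substacks. Since $M$ is Cohen--Macaulay, every vector bundle $Q$ on $M$
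satisfies
\begin{equation}\label{eq:depth}
H^i(\Mm,Q)=H^i(M,Q)\qquad(i\le2).
\end{equation}

\begin{lemma}\label{lem:weights}
The weights of $\Gm$ on $H^2(\Mm,\Oo)$ are nonnegative.
\end{lemma}

\begin{proof}
By \eqref{eq:depth} and rationality of the singularities, we may replace
$\Mm$ by an equivariant projective resolution of $M$. Every point there has
a limit as $z\in\Gm$ tends to $0$. So the resolution is filtered by its
attracting Bia\l ynicki-Birula cells. The local cohomology of $\Oo$ along a
cell with normal bundle $N$ is filtered by the cohomology of the bundles
$\op{Sym}^aN\otimes\det N$ on the cell. The fiber coordinates of the cell
have positive weights. The conormal coordinates have negative weights, so
$N$ contributes positive weights as well.
\end{proof}

\section{Quantization}\label{sec:quant}

\subsection{The algebra}

A quantization of a smooth symplectic variety has a period
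$[\omega]+\sum_{i\ge1}\hbar^i\omega_i$ in $H^2_{dR}[[\hbar]]$, defined in
\cite{BK}. Let $\Dd_\hbar$ be the Rees algebra of the sheaf of differential
operators on half-forms on $\Xx$.

\begin{proposition}\label{prop:algebra}
There is a $\Gm$-equivariant quantization $\Aa$ of $\Mm$, with $\hbar$ of
weight $1$, such that:
\begin{enumerate}
\item[(a)] the period of $\Aa|_{M^\circ}$ vanishes;
\item[(b)] the homogeneous sections of $\pi_*(\Aa|_{T^*\Xx})$ span
$\Dd_\hbar$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathsf{D}$ be the formal Weyl algebra. By \cite[Section 3]{BK}, a
quantization is a lifting of the torsor of formal Darboux coordinates to the
Harish-Chandra pair $\langle\op{Aut}\mathsf{D},\op{Der}\mathsf{D}\rangle$.
This description is \'etale local, so it applies to $\Mm$.

The group $\Gm\times\mu_2$ acts on this pair. The first factor scales
$\hbar$ and the momenta. The second acts by conjugation with the
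anti-automorphism of $\mathsf{D}$ that fixes the coordinates and changes the
sign of $\hbar$. Let $\mu_2$ act trivially on $\Mm$.

We construct an equivariant lifting one power of $\hbar$ at a time. The
kernel at step $j\ge1$ consists of the derivations $\hbar^j\{f,-\}$. By
\cite[Section 2]{BK} the obstruction lies in the second de Rham cohomology
group $\op{Ob}$ of the bundle of jets of Hamiltonian vector fields. There is
an exact sequence
\[
H^2(\Mm,\Oo)\longrightarrow\op{Ob}\longrightarrow H^3_{dR}(\Mm).
\]
Our group is diagonalizable, so the equivariant obstruction lies in the
eigenspace where $\Gm$ has weight $1-j$ and $\mu_2$ acts by $(-1)^j$. For
odd $j$ this eigenspace is zero, because $\mu_2$ acts trivially on
$\op{Ob}$. For even $j$ it is zero by Lemma~\ref{lem:weights}, because
$\Gm$ acts trivially on de Rham cohomology. This constructs $\Aa$.

The period is natural. Equivariance under $\Gm$ forces $\omega_i=0$ for
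$i\ne1$, and equivariance under $\mu_2$ forces $\omega_1=0$; see
\cite[Section 2.3]{Los}. This proves (a).

The morphism $\pi$ is affine and $\op{Sym}T_\Xx$ is nonnegatively graded. So
the homogeneous sections in (b) span a flat graded $\cc[\hbar]$-algebra with
reduction $\op{Sym}T_\Xx$. Such an algebra is the Rees algebra of a sheaf of
twisted differential operators. The action of $\mu_2$ identifies that sheaf
with its opposite. Its class $c$ therefore satisfies $c=c_1(K_\Xx)-c$, which
proves (b).
\end{proof}

\subsection{The module}

We will need to treat the generic point of $M^\vee$ as well as its closed
points. So let $k\supset\cc$ be a field, and put $\oo=k[[\hbar]]$ and
$\kk=k((\hbar))$. Fix $b\in B^\circ(k)$ and a line bundle $L$ on $P=P_b$
with class in $\op{Pic}^0$. Write $P^\circ=P_b^\circ$ and $E=E_{b,L}$.

We use the following theorem of Baranovsky, Ginzburg, Kaledin and Pecharich,
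valid over any field of characteristic zero. A line bundle $L$ on a smooth
projective Lagrangian $P$ lifts to a complete $\hbar$-flat module over a
quantization, provided that $\omega_i|_P=0$ for all $i\ge1$ and
$2c_1(L)=c_1(K_P)$ in de Rham cohomology. This is
\cite[Theorem 1.1.4 and (1.1.3)]{BGKP}, combined with the injectivity of
$H^2(P,\Omega^{\ge1})\to H^2_{dR}(P)$. Both conditions hold for us. We
obtain an $\Aa$-module $\widehat L$ lifting $L$.

We filter $\Dd_\oo=\Dd_\hbar\otimes_{\cc[\hbar]}\oo$ by the order of
operators, so that its associated graded is $\op{Sym}T_\Xx\otimes\oo$.
Characteristic varieties refer to this filtration.

\begin{proposition}\label{prop:module}
There is a coherent $\Dd_\oo$-module $\Nn$ on $\Xx_\oo$ such that:
\begin{enumerate}
\item[(a)] $\Nn/\hbar\Nn=\pi_*(L|_{P^\circ})$;
\item[(b)] the characteristic variety of $\Nn$ is contained in
$h^{-1}(0)_\oo$;
\item[(c)] $\Nn$ is a vector bundle of rank $r$ over $U_\oo$.
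\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Theta$ be a linearized ample line bundle on $M$. Each power of
$\Theta$ lifts to an equivariant left $\Aa$-module that is locally free of
rank one. Indeed, the obstructions have negative weight in $H^2(\Mm,\Oo)$.

Extend scalars to $k$. Choose $a>0$ and a surjection
$Q_0=(\Theta^{-a})^{\oplus l}\to L$, with kernel $Q$. Put
$Q_1=\Theta^{-a'}$, where $a'$ is so large that $Q_1^\vee\otimes Q_0$ and
$Q_1^\vee\otimes Q$ are globally generated and have no $H^1$. Let
$\widehat Q_0$ and $\widehat Q_1$ be equivariant lifts.

Ample line bundles on $P$ have no higher cohomology. So
$\op{Hom}(\widehat Q_i,\widehat L)$ is a finite free $\oo$-module with
reduction $\op{Hom}(Q_i,L)$. In particular our surjection lifts to
$q:\widehat Q_0\to\widehat L$. By \eqref{eq:depth} and the choice of $a'$,
each homogeneous $\gamma\in\op{Hom}(Q_1,Q_0)$ has a homogeneous lift
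$\widehat\gamma:\widehat Q_1\to\widehat Q_0$.

Choose homogeneous $\beta_1,\dots,\beta_s\in\op{Hom}(Q_1,Q_0)$ that map to a
basis of $\op{Hom}(Q_1,L)$. The maps $q\widehat\beta_i$ form an $\oo$-basis
of $\op{Hom}(\widehat Q_1,\widehat L)$. For each $\gamma$ there are
therefore unique $c_i(\gamma)\in\oo$ such that
\[
\rho_\gamma=\widehat\gamma-\sum_i c_i(\gamma)\,\widehat\beta_i
\qquad\text{satisfies}\qquad q\rho_\gamma=0 .
\]
The reductions of the $\rho_\gamma$ span $\op{Hom}(Q_1,Q)$. Choose a finite
set $\Xi$ of homogeneous elements $\gamma$ with two properties:
\begin{enumerate}
\item[(i)] the reductions of the $\rho_\gamma$ for $\gamma\in\Xi$ generate
$Q$;
\item[(ii)] those $\gamma\in\Xi$ whose degree exceeds all the degrees of the
$\beta_i$ generate $Q_0$ outside $h^{-1}(0)$.
\end{enumerate}
To achieve (ii), multiply a set of generators by high powers of the $H_i$.

Locally on $\Xx$, the modules $\widehat Q_i|_{T^*\Xx}$ are free on
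homogeneous generators. By Proposition~\ref{prop:algebra}(b), their
homogeneous sections span locally free $\Dd_\hbar$-modules, and
$\widehat\gamma$ and $\widehat\beta_i$ are matrices of differential
operators. Each $\rho_\gamma$ is a finite $\oo$-linear combination of these.
So $(\rho_\gamma)_{\gamma\in\Xi}$ is a map of locally free $\Dd_\oo$-modules.
Define $\Nn$ to be its cokernel.

Assertion (a) follows from (i). For $\gamma$ as in (ii), the principal
symbol of $\rho_\gamma$ is $\gamma$, and this gives (b). Over $U$ the set
$h^{-1}(0)$ is the zero section, so $\Nn$ is $\Oo$-coherent on $U_\oo$.

The map $\Nn\to\pi_*\widehat L$ induced by $q$ is an isomorphism modulo
$\hbar$. Its target is flat, so it is an isomorphism modulo every power of
$\hbar$. By the local criterion of flatness, $\Nn$ is locally free of rank
$r$ along the special fiber of $U_\oo$. On the generic fiber it is a
coherent sheaf with a connection, so it is locally free there too.
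\end{proof}

Over $U$ the twist by half-forms can be removed. A homogeneous system of
parameters for $A$ restricts on each cotangent fiber to $n$ forms with no
common nonzero root. Their resultant trivializes a nonzero power of $K_U$.
This gives a flat connection with finite monodromy on $K_U$, which
identifies $\Dd_\hbar|_U$ with the Rees algebra of ordinary differential
operators. Thus $\Nn|_{U_\oo}$ is a vector bundle with a flat
$\hbar$-connection $\hbar\nabla$, and its reduction is $(E,\theta)$.

\section{Regular singularities}\label{sec:regular}

\begin{proposition}\label{prop:regular}
The connection $\nabla$ on $\Nn|_{U_\kk}$ has regular singularities and
rational exponents.
\end{proposition}

Fix a component $W_0$ of $W$ and coordinates as in Lemma~\ref{lem:poles}.
Put $\partial=t\,\partial/\partial t$.

\subsection{The $p$-curvature}

All our data are finitely presented. We may therefore choose finitely
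generated subrings $R_0\subset k$ and $R\subset\oo$ with the following
properties.
\begin{itemize}
\item The ring $R$ contains $R_0[\hbar]$, and setting $\hbar=0$ maps $R$
onto $R_0$.
\item The stack $\Xx$, the functions $H_i$, the pair $P^\circ\subset P$ and
the bundle $L$ are defined over $R_0$. So are the equations of
Lemma~\ref{lem:poles} and the isomorphism in
Proposition~\ref{prop:module}(a).
\item The fibers of $P$ over $R_0$ are smooth, projective and geometrically
connected. In each of them the part over $U$ is dense, and the complement of
$P^\circ$ has codimension at least $2$.
\item The module $\Nn$ is defined over $R$, and is a vector bundle over
$U_R$.
\end{itemize}
These properties can be preserved when finitely many elements are added to
$R$.

Let $s$ be a closed point of $\op{Spec}R_0\subset\op{Spec}R$ of large residue
characteristic $p$. Let $\eta$ be the generic point of a component of
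$\op{Spec}(R/p)$ through $s$. Any given nonzero element of $R$, for instance
$\hbar$, is nonzero at $\eta$ once $p$ is large.

\begin{lemma}\label{lem:pcurv}
At the generic point of $U_\eta$, all eigenvalues of the $p$-curvature
$\psi=\nabla_\partial^p-\nabla_\partial$ have positive valuation along
$W_0$.
\end{lemma}

\begin{proof}
In characteristic $p$ there is a ring homomorphism $\iota$ from
$\op{Sym}T$ to the center of the Rees algebra of differential operators,
given on functions and vector fields by
\[
\iota(f)=f^p,\qquad \iota(v)=\hbar^p\,(v^p-v^{[p]});
\]
see \cite[Section 1.3]{BMR}. Our local trivializations of $\Dd_\hbar$,
including the one over $U$, differ by rational multiples of forms
$d\log g$. For large $p$ such a change is conjugation by an integer power of
$g$, which fixes the center. So $\iota(H_i)$ is a global central section of
$\Dd_\hbar$ on $\Xx$ modulo $p$.

Choose a complete discrete valuation ring $\oo'$, with uniformizer $\varpi$,
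and a map $\op{Spec}\oo'\to\op{Spec}R$ sending the generic point to $\eta$
and the closed point to $s$. Put $\Nn'=\Nn\otimes_R\oo'$. Then
$\Nn'/\varpi\Nn'$ is the direct image of a line bundle on $P^\circ$, over
the residue field of $\oo'$. The surjections
\[
\Nn'/\varpi\Nn'\longrightarrow\varpi^j\Nn'/\varpi^{j+1}\Nn'
\]
are isomorphisms over $U$. They are isomorphisms everywhere, because a line
bundle on $P^\circ$ has no torsion.

Suppose that $c\in\oo'$ and that $\iota(H_i)-c$ maps $\Nn'$ into
$\varpi^j\Nn'$. It then induces an endomorphism of this line bundle. The
endomorphism is a scalar, since $P^\circ$ has only constant functions. After
correcting $c$ by a multiple of $\varpi^j$ we may thus replace $j$ by
$j+1$. In the limit we find that $\iota(H_i)$ acts on $\Nn'|_U$ by a
constant $c_i\in\oo'$.

Lemma~\ref{lem:poles} gives an equation
$\tau^r+a_1\tau^{r-1}+\dots+a_r=0$, in which each $a_l$ is a polynomial in
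the $H_i$ with coefficients vanishing on $W_0$. Apply $\iota$ to it and
substitute $c_i$ for $\iota(H_i)$. We get a monic equation for
$\iota(\tau)=\hbar^p\psi$ whose lower coefficients vanish on $W_0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:regular}}

We use the normal form of Fuchs and Turrittin, as in
\cite[Section 11]{Kat}. After a substitution $t=z^a$, there is a basis over
the function field in which
\[
\nabla_\partial=\partial+z^{-l}\Phi .
\]
Here the matrix $\Phi$ is regular along $z=0$, with restriction $\Phi_0$.
Either $l=0$, which is the regular case, or $l>0$ and $\Phi_0$ is not
nilpotent. Enlarge $R$ so that this basis is defined over its fraction field
and survives at $\eta$.

If $l>0$, then $\psi=z^{-pl}(\Phi_0^p+O(z))$ has an eigenvalue of negative
valuation. This contradicts Lemma~\ref{lem:pcurv}. Hence the singularity is
regular.

Now $\psi=\Phi_0^p-\Phi_0+O(z)$. By the lemma, the eigenvalues of $\Phi_0$
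at the generic point of $W_{0,\eta}$ lie in $\mathbb{F}_p$. By generic
flatness, a transcendental element of a finitely generated domain of
characteristic zero remains transcendental at every generic point modulo $p$
when $p$ is large. So the characteristic polynomial of $\Phi_0$ has
algebraic coefficients.

We may add its roots to $R_0$. They reduce into $\mathbb{F}_p$ at every
closed point $s$ of large characteristic. An algebraic number with this
property at almost all primes is rational, by Kronecker's theorem. These
roots are the exponents of $\nabla$ along $W_0$.\qed

\section{The parabolic structure}\label{sec:parabolic}

\subsection{Passing to a cover}

Let $m$ be a common multiple of the $e_j$ and of the denominators of the
exponents. Kawamata's construction gives a finite Galois cover
$g:\Ubar'\to\Ubar$, with group $\Gamma$, ramified to order $m$ along every
component of $W$. The variety $\Ubar'$ is smooth and
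$W'=g^{-1}(W)_{\rm red}$ has simple normal crossings. The remaining
branching is along auxiliary very ample divisors, whose inertia groups
generate $\Gamma$. Put $U'=g^{-1}(U)$. No nontrivial \'etale cover of $U$ is
dominated by $U'$, so
\begin{equation}\label{eq:pi1}
\pi_1(U')\longrightarrow\pi_1(U)\quad\text{is surjective.}
\end{equation}

Reflexive parabolic extensions of $E$ with weights in
$\frac1m\mathbb{Z}$ correspond to $\Gamma$-equivariant reflexive extensions
of $g^*E$ to $\Ubar'$. The parabolic Chern numbers are the Chern numbers
upstairs divided by $|\Gamma|$; see \cite{Bis,IS}. Let $\lambda$ be the
pullback of an ample class on $\Ubar$.

\begin{proposition}\label{prop:limit}
The Higgs bundle $g^*E$ has a $\Gamma$-equivariant reflexive extension $E'$
to $\Ubar'_k$, on which the Higgs field is logarithmic with nilpotent
residues, such that
\[
c_1(E')\equiv0\quad\text{numerically},\qquad
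\op{ch}_2(E')\cdot\lambda^{n-2}\ge0 .
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:regular}, the connection $g^*\Nn$ on $U'_\kk$ has a
Deligne extension to $\Ubar'_\kk$ with nilpotent residues \cite{Del}. This
extension is unique, hence equivariant. Its Chern classes vanish in de Rham
cohomology \cite[Appendix B]{EV}.

Glue it to $g^*\Nn$ on $U'_\oo$. We get a vector bundle on the complement of
$W'\times\{\hbar=0\}$, which has codimension $2$ in $\Ubar'_\oo$. Let
$\overline{\Nn}$ be its reflexive extension. The operator $\hbar\nabla$
extends to $\overline{\Nn}$ with logarithmic poles and nilpotent residues.

The sheaf $\overline{\Nn}$ is flat over $\oo$, so its two fibers have the
same Chern numbers. The special fiber is a torsion-free extension of $g^*E$.
Let $E'$ be its reflexive hull. Passing to the hull leaves $c_1$ unchanged
and adds an effective class to $\op{ch}_2$.
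\end{proof}

\subsection{Proof of Theorems~\ref{mt:harmonic} and~\ref{mt:quantum}}
\label{ssec:harmonic}

Take $k=\cc$, and let $E_\bullet$ be the parabolic sheaf corresponding to
$E'$. The generic fiber of $E$ is one-dimensional over the field $\cc(P)$,
and this field is generated over $\cc(U)$ by the components of $\theta$.
Hence there are no Higgs subsheaves of intermediate rank, and $E_\bullet$ is
stable.

We apply two theorems of Mochizuki about stable reflexive logarithmic
parabolic Higgs sheaves with numerically trivial first Chern class. The
first is the inequality $\op{ch}_2^{\rm par}\cdot\lambda^{n-2}\le0$
\cite[Theorem 1.7]{Moc}. By Proposition~\ref{prop:limit} it is an equality
for $E_\bullet$. The second says that, in the case of equality, the sheaf is
a parabolic bundle with an adapted pluriharmonic metric
\cite[Theorem 1.4 and Remark 1.6]{Moc}. For $n=1$ the condition on
$\op{ch}_2$ is empty and the result is Simpson's \cite{Sim}.

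The residues are nilpotent and the weights are rational. The local system is
therefore semisimple, with quasi-unipotent monodromy around $W$
\cite{Sim,Moc}. It is irreducible because $E$ is indecomposable. This proves
Theorem~\ref{mt:harmonic}. Theorem~\ref{mt:quantum} is the combination of
Propositions~\ref{prop:module}, \ref{prop:regular}
and~\ref{prop:limit}.\qed

\section{The character variety}\label{sec:component}

We now show that our local systems have no further deformations with the
same local monodromy. The main point is that the spectral variety of any
such deformation is again a fiber of $h$.

\subsection{The size of the local monodromy}

Fix $j\in J$. We work in an \'etale chart of $\Xx$ with coordinates
$(u,x_2,\dots,x_n)$, where $u^{e_j}=t$. Let $\xi_1$ be the momentum
conjugate to $u$. Let $\nu_j$ be the pole order along $u=0$ of the
characteristic polynomial of $\xi_1$ on $P_b$, that is, the largest pole
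order of a coefficient. We may assume that $\nu_j$ is the same for all
$b\in B^\circ$.

For a local system of rank $r$ on $U$ with quasi-unipotent monodromy $T_j$
around $W_j$, define the \emph{defect}
\[
\delta_j=\min_{\zeta\in\cc}\ \op{rank}\,(T_j^{e_j}-\zeta).
\]
Under the correspondence of \cite{Sim}, the generalized eigenspaces of
$T_j^{e_j}$ match the graded pieces $\op{Gr}_a$ of the parabolic structure
in our chart. The Jordan type of the monodromy matches that of the residue.
Thus
\begin{equation}\label{eq:defect}
\delta_j=r-\max_a\ \dim\ker\bigl(\op{Res}\,|\,\op{Gr}_a\bigr).
\end{equation}
The same formula holds for the Deligne extension of a connection. We use it
to define the defect over any field.

\begin{lemma}\label{lem:defect}
The defect of $E'$ is at most $\nu_j$.
\end{lemma}

\begin{proof}
The sheaf $\overline{\Nn}$ is free at the generic points of
$W'\times\{\hbar=0\}$. The pieces $\op{Gr}_a$ are the isotypic summands of
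its restriction to $W'$, under the subgroup of index $e_j$ in the inertia
group. Kernels can only grow under specialization. So it suffices to bound
the defect of $\Nn_\kk$.

Let $\Oo$ be the local ring of our chart of $\Xx_\oo$ at the generic point
of $u=\hbar=0$. Let $V$ be the stalk of $\Nn$ there, modulo its
$u$-torsion. It embeds in the free $\Oo[1/u]$-module $V[1/u]$. Since
$\Nn/\hbar\Nn$ has no $u$-torsion, its stalk is still $V/\hbar V$.

Choose a good filtration $F_\bullet$ on $V$. The equations of
Lemma~\ref{lem:poles} are homogeneous, so $u\xi_1,\xi_2,\dots,\xi_n$ vanish
on $h^{-1}(0)$. By Proposition~\ref{prop:module}(b) they act nilpotently on
$\op{gr}^FV$, which is therefore finitely generated over $\Oo[\xi_1]$. After
shifting indices, we may assume that $\xi_1$ identifies all the quotients
$F_{i+1}/F_i$ for $i\ge0$ with one module $G$. This module is killed by a
power of $u$.

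Let $\mu$ be the length of $G$ at the prime $(u)$. It is the multiplicity of
the conormal bundle of $u=0$ in the characteristic cycle of the regular
holonomic module $V[1/\hbar]$. So it is the dimension of the space of
vanishing cycles, and it bounds the rank of $T-1$ for the monodromy $T$ of
that module. The trivializations of $\Dd_\hbar$ on the chart and on $U$ give
monodromies that differ by a scalar. Hence the defect of $\Nn_\kk$ is at
most $\mu$.

It remains to show that $\mu\le\nu_j$. Write $\ell$ for length. The module
$F_i/F_0$ has length $i\mu$ at $(u)$, so
\[
i\mu\le\ell\bigl(F_i/(F_0+\hbar F_i)\bigr)
\le\ell(\overline F_i/\overline F_0)
+\ell\bigl((F_i\cap\hbar V)/\hbar F_i\bigr),
\]
where $\overline F_i$ is the image of $F_i$ in $V/\hbar V$. Any two good
filtrations on $\hbar V$ are comparable, so
$F_i\cap\hbar V\subset\hbar F_{i+c}$ for a fixed $c$. The last term is
therefore at most the length of the kernel of $\hbar$ on $F_{i+c}/F_i$. This
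is bounded independently of $i$.

Finally, $\overline F_i=\sum_{l\le i}\xi_1^l\,\overline F_0$. Over the
completion of $\Oo/\hbar$, split the generic fiber into the part where the
eigenvalues of $\xi_1$ are integral and the complementary part. Choose a
lattice $\Lambda_-$ in the first that is stable under $\xi_1$, and a lattice
$\Lambda_+$ in the second that is stable under $\xi_1^{-1}$. The determinant
of $\xi_1$ on the second part has a pole of order $\nu_j$. So
\[
\sum_{l\le i}\xi_1^l(\Lambda_-\oplus\Lambda_+)
=\Lambda_-\oplus\xi_1^i\Lambda_+
\]
contains $\Lambda_-\oplus\Lambda_+$ with colength $i\nu_j$. Comparing
lattices gives $\ell(\overline F_i/\overline F_0)=i\nu_j+O(1)$. Divide by
$i$ and let $i$ tend to infinity.
\end{proof}

\begin{lemma}\label{lem:polebound}
For any logarithmic parabolic Higgs bundle on $(\Ubar,W)$ with nilpotent
residues, the characteristic polynomial of $\theta(\partial/\partial u)$ has
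pole order at most $\delta_j$ along $u=0$. The characteristic polynomials of
the $\theta(\partial/\partial x_i)$ have no pole there.
\end{lemma}

\begin{proof}
Choose a lattice $\Lambda$ of the parabolic structure in our chart so that
the piece attaining the maximum in \eqref{eq:defect} is the smallest step of
the flag in $\Lambda/u\Lambda$. The residue on $\Lambda/u\Lambda$ then has
rank at most $\delta_j$. So every exterior power of
$\theta(\partial/\partial u)$ has pole order at most $\delta_j$. The other
components of $\theta$ preserve $\Lambda$.
\end{proof}

\subsection{Deforming the spectral variety}

The characteristic polynomial of a Higgs field of rank $r$ on $U$ amounts to
a \emph{spectral cycle}, that is, a family of $r$ unordered points in the
fibers of $T^*U$.

\begin{proposition}\label{prop:rigid}
Consider a spectral cycle over $\cc[[\epsilon]]$ with special fiber
$P_b\cap T^*U$, where $b\in B^\circ$. Suppose that, for each $j\in J$, the
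characteristic polynomial of $\xi_1$ has pole order at most $\nu_j$ along
$u=0$, and those of $\xi_2,\dots,\xi_n$ have no pole. Then the cycle is the
fiber of $h$ over a $\cc[[\epsilon]]$-point of $B$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the normalization of the closure of the cycle in
$T^*\Xx\times\op{Spec}\cc[[\epsilon]]$. Its special fiber $\Sigma_0$ has pure
dimension $n$.

Consider the part of $\Sigma_0$ over $W_j$. There $\xi_2,\dots,\xi_n$
satisfy monic equations. The function $\xi_1$ is a root of $u^{\nu_j}$ times
its characteristic polynomial. By the definition of $\nu_j$, this product is
nonzero modulo $(u,\epsilon)$. So the fibers of $\Sigma_0$ over $W_j$ have
dimension at most $1$, and the generic one is finite. This part of
$\Sigma_0$ therefore has dimension at most $n-1$.

Over $U$ the scheme $\Sigma$ is finite. It is \'etale over the generic point
of $U\times\{0\}$, where the $r$ points are distinct. Hence $\Sigma_0$ is
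irreducible and generically reduced. It is a Cartier divisor in a normal
stack, so it is reduced. It is finite and birational over the smooth variety
$P_b^\circ$, and so it equals $P_b^\circ$.

By \eqref{eq:functions}, every function on $\Sigma$ is a constant plus
$\epsilon$ times another function on $\Sigma$. Iterating, we see that each
$H_i$ agrees with an element of $\cc[[\epsilon]]$ in the local ring at the
generic point of $\Sigma_0$. So $\Sigma$ lies in one fiber of $h$. Both
cycles have degree $r$, and they coincide.
\end{proof}

\subsection{Proof of Theorem~\ref{mt:component}}

Let $S=M^\vee\times_{B^\circ}M^\circ$ and take $k=\cc(S)$. Over $k$ the
fiber $P$ has a rational point, so the generic point of $M^\vee$ is
represented by a line bundle $L$. Apply Proposition~\ref{prop:limit} and
spread $E'$ out over a dense open subset $S_1\subset S$. After shrinking
$S_1$, the argument of Section~\ref{ssec:harmonic} applies to each member of
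this family. The resulting local systems have fixed local monodromy
$\mathbf{c}$. By Lemma~\ref{lem:defect} its defects satisfy
$\delta_j\le\nu_j$.

Let $\bM$ be the set of semisimple local systems of rank $r$ on $U'$ with
unipotent monodromy around $W'$. It has two algebraic structures. In the
Betti structure it is an affine variety. In the Dolbeault structure it is
the quasi-projective moduli space of polystable logarithmic Higgs bundles
with nilpotent residues and vanishing Chern classes, and its Hitchin map is
proper. The two classical topologies agree, by the theorems of Bakker,
Brunebarbe and Tsimerman \cite{BBT} and of Tran \cite{Tra}.

By \eqref{eq:pi1}, pullback embeds $\bM(U,\mathbf{c})$ as a locally closed
Betti subvariety of $\bM$. This subset is also constructible in the
Dolbeault structure. Indeed, it consists of the stable Higgs bundles with a
$\Gamma$-linearization that descends them over $U$ and has the prescribed
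inertia characters and residues along $W'$. Its closure is therefore a
closed subvariety for both structures.

The irreducible components of a complex variety are the closures of the
connected components of the locus where it is a topological manifold. So the
closure of $\bM(U,\mathbf{c})$ has the same components in both structures.
Let $\overline Z$ be one that contains the image of $S_1$, and put
$Z=\overline Z\cap\bM(U,\mathbf{c})$ and $d=\dim Z$.

We first show that $d\le2n$. By Lemma~\ref{lem:polebound}, the spectral
cycles of the points of $Z$ satisfy the pole bounds of
Proposition~\ref{prop:rigid}. These are closed conditions, so they hold on
the Hitchin image of $\overline Z$. By that proposition, every arc in the
Hitchin image through a general point of the image of $B$ comes from $B$.
The Hitchin image is irreducible, so it has dimension $n$.

It follows that the quasi-projective variety $\overline Z$ contains a
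projective subvariety of dimension $d-n$. Its fundamental class is nonzero,
so $H_{2(d-n)}(\overline Z,\mathbb{Q})\ne0$. But $\overline Z$ is
homeomorphic to an affine variety of dimension $d$, which has no homology
above degree $d$. Hence $2(d-n)\le d$, that is, $d\le2n$.

Next we check that the image in $Z$ of a general point of $S_1$ determines
$(b,L)$. The spectral variety determines $b$. Pull back the level zero
lattice of the parabolic bundle to $\Xx$, and take the
$\op{Sym}T_\Xx$-module that it generates in the sheaf of rational sections
of $E_{b,L}$. This is a torsion-free sheaf of rank one on $P_b^\circ$. Its
double dual extends uniquely to a line bundle $L(\Delta)$ on $P_b$, with
$\Delta$ supported outside $T^*U$. Over the generic point of $S$, the
divisor $\Delta$ is defined over $k$. Since $\cc(B)$ is algebraically closed
in $k$, it is the restriction of a fixed divisor on $M^\circ$. We can
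therefore recover $L$.

Thus $S\to M^\vee$ factors rationally through the image of $S_1$ in $Z$.
That image has dimension at least $2n$, so it is dense in $Z$ and $d=2n$. We
have obtained a generically finite dominant map $Z\dashrightarrow M^\vee$,
through which $S\to M^\vee$ factors. The generic fiber of $S\to M^\vee$ is
geometrically integral. Hence $Z\dashrightarrow M^\vee$ is birational.\qed

\subsection{Proof of Corollary~\ref{cor:converse}}

Every point of $M$ has a limit as $z\to0$. Let $X$ be the fixed component
whose attracting cell is open. At a fixed point, the symplectic form pairs
the tangent directions of weights $w$ and $1-w$. So only the weights $0$ and
$1$ occur along $X$. The open cell is then a vector bundle over $X$, and the
contraction of $\omega$ with the Euler field identifies it symplectically
with $T^*X$.

The fiber over the vertex of $B$ is projective and invariant, so it lies in
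the union of the repelling cells. These are isotropic, since their weights
are nonpositive. A conical isotropic subvariety of $T^*X$ is contained in the
zero section over a dense open set $U\subset X$. By the graded Nakayama
lemma, $T^*U\to U\times B$ is finite, and it is surjective by dimension. The
smooth fibers of a projective Lagrangian fibration are abelian varieties. So
we have a conical integrable system on $U$, and Theorem~\ref{mt:component}
applies.\qed

\end{document}
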